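# Effective semipositivity: the relative freeness conjectures of Kawamata and Popa–Schnell

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Kawamata's relative version of Fujita's freeness conjecture in every dimension, in its sharp local form and for reducible fibre spaces. We show that the Popa–Schnell conjecture holds with its predicted bound at every regular value, and that it is false at singular values, where no bound depending only on the dimension exists. We also prove that $|K_Y+(n+2)H|$ defines an injective morphism for every ample divisor $H$ on a smooth projective $n$-fold $Y$.

## 1. Introduction

We work over $\mathbb C$. Throughout, $Y$ is a smooth projective variety of dimension $n\ge1$ and $y\in Y$ is a closed point.

Kawamata's semipositivity theorem for reducible fibre spaces ([Ka09]; see also [FF]) says that $R^qf_*\omega_{X/Y}(B)$ is nef, under normal crossing and unipotency hypotheses. Nefness alone produces no sections. The effective problem is to find the twist that makes such a sheaf globally generated.

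We say that a $\mathbb Q$-divisor $L$ satisfies $(\mathrm F_y)$ if it is nef and
$$L^n>n^n,\qquad L^d\cdot Z\ge n^d\quad\text{for every subvariety } Z\ni y \text{ of dimension } 0<d<n .$$
If $H$ is an ample divisor, then $lH$ satisfies $(\mathrm F_y)$ for $l\ge n+1$, and also for $l=n$ if $H^n\ge2$.

Let $f:X\to Y$ be a surjective morphism of smooth projective varieties. There are two main conjectures.

* **Kawamata** [Ka02, Conjectures 1.3 and 1.4]. If $f$ is smooth outside a normal crossing divisor and a line bundle $L$ satisfies $(\mathrm F_y)$, then $R^qf_*\omega_X\otimes L$ is generated by global sections at $y$. As in [Ka09], we take normal crossings to be simple.
* **Popa–Schnell** [PS, Conjecture 1.3]. For any $f$ and any ample $H$, the sheaf $f_*\omega_X^{m}\otimes H^{l}$ is globally generated for $l\ge m(n+1)$.

### Previous results

For $f=\mathrm{id}$ these contain Fujita's freeness conjecture and its stronger local form [Ka97]. Angehrn and Siu [AS] proved freeness of $K_Y+lH$ with a quadratic bound. Han [Han] recently obtained $l\ge 1.777\,n$, together with results on separation of points. A proof for $l\ge n+1$ has been announced by OpenAI ([OAI]; see [Dao]), and an analytic solution is claimed in [Ch]. Fujita's very ampleness conjecture remains open [Dao].

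Kawamata [Ka02] treated the relative conjecture with $l\ge n+1$ for $n\le4$. The Popa–Schnell conjecture is known when $H$ is globally generated or $n=1$ [PS]. Generic generation was proved in [Du], [Den] and [DM], with the predicted bound in low dimensions and with bounds quadratic in $n$ in general. Iwai [Iw] proved generation at all regular values for $l\ge m(n+1)+n(n-1)/2$.

### New results

**Theorem A.** *Let $(X,B)$ be a projective simple normal crossing pair with $B$ reduced. Let $f:X\to Y$ be a morphism that maps every stratum of $(X,B)$ onto $Y$. Suppose that, over a Zariski neighbourhood of $y$, all strata are smooth outside a simple normal crossing divisor. If a line bundle $L$ satisfies $(\mathrm F_y)$, then $R^qf_*\omega_X(B)\otimes L$ is generated by global sections at $y$, for every $q$.*

This proves Kawamata's conjecture, with no assumption on monodromy. Already for $f=\mathrm{id}$ it goes beyond the bound $n+1$: the divisor $K_Y+nH$ is free whenever $H^n\ge2$.

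**Theorem B.** *Let $L$ be a line bundle satisfying $(\mathrm F_y)$.*

1. *Let $f:X\to Y$ be a surjective morphism of smooth projective varieties and let $y$ be a regular value. Then $f_*\omega_{X/Y}^{m}\otimes\omega_Y\otimes L$ is generated at $y$ for all $m\ge1$. In particular, the Popa–Schnell conjecture holds at every regular value.*
2. *Let $f:(X,\Delta)\to Y$ be a KSBA-stable family, and let $m\ge2$ be such that $m(K_{X/Y}+\Delta)$ is Cartier. Then $f_*\mathcal O_X(m(K_{X/Y}+\Delta))\otimes\omega_Y\otimes L$ is generated at $y$.*

**Theorem C.** *The Popa–Schnell conjecture is false in every dimension $n\ge2$. More precisely, for every $l\ge1$ there are a surjective morphism $f:X\to Y$ of smooth projective varieties with connected fibres and $\dim Y=n$, and an ample $H$ on $Y$, such that $f_*\omega_X\otimes H^l$ is not globally generated.*

**Theorem D.** *Let $L$ be an ample line bundle with $L^d\cdot Z>(n+1)^d$ for every subvariety $Z\subseteq Y$ of dimension $d>0$. Then $|K_Y+L|$ defines an injective morphism. This applies to $L=lH$ with $H$ ample and $l\ge n+2$.*

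Theorem D is the point-separation part of Fujita's very ampleness conjecture. We do not prove separation of tangent vectors. The identity map of $\mathbb P^n$ shows that the bounds in Theorems A, B and D are sharp.

Theorems A and B follow from the next result. It treats several boundaries with a single divisor, which is what non-unipotent monodromy requires.

**Theorem E.** *Let $L$ satisfy $(\mathrm F_y)$. Let $\Delta_1,\dots,\Delta_r$ be effective $\mathbb Q$-divisors such that each $(Y,\Delta_i)$ is klt at $y$. Then there is an effective $\mathbb Q$-divisor $D$ such that:*

* *$L-D$ is ample;*
* *none of the pairs $(Y,\Delta_i+D)$ is lc at $y$;*
* *at least one of them is klt on a punctured neighbourhood of $y$.*

### Method and credit

We minimize an exponential sum of vanishing orders, corrected by log discrepancies. Such functionals, and divisors made from bases of sections, come from K-stability [FO], [AZ], [BLXZ]. The use of the summation formula for convexity follows [XZ]. Specialization from general points of a centre is the idea of [AS], and the passage from Hodge bundles to klt boundaries is that of [Ka02].

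To my understanding, [OAI] also minimizes a functional of this kind and excludes positive-dimensional centres by a first moment estimate. I claim no priority for that strategy. I have not had access to that text, and no result of [OAI] or [Ch] is used.

Two further ingredients give the results above. We minimize over tuples of valuations, which handles several boundaries at once. We also use all degrees of the section ring together. The resulting divisor then has a large component that misses $y$, and discarding it lowers the constant from $n+1$ to $n$.

## 2. Preliminaries

We use standard facts on multiplier ideals $\mathcal J$ from [Laz]. Let $\mathrm{Val}_y$ be the set of quasi-monomial valuations whose centre, a closed subvariety of $Y$, contains $y$. It includes the trivial valuation, whose centre is $Y$.

In this section $\Delta$ is an effective $\mathbb Q$-divisor with $(Y,\Delta)$ klt at $y$, and $A_\Delta$ is its log discrepancy function. For an effective $\mathbb R$-divisor $D$, the pair $(Y,\Delta+D)$ is lc at $y$ if and only if $v(D)\le A_\Delta(v)$ for all $v\in \mathrm{Val}_y$.

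An *order function* on a finite-dimensional vector space $V$ is a function $\chi$ on $V\setminus\{0\}$, with values in a totally ordered set, such that each $F^\lambda V=\{\chi\ge\lambda\}\cup\{0\}$ is a subspace. A basis is *adapted* if each $F^\lambda V$ is spanned by part of it. Any two filtrations have a common adapted basis. For real-valued $\chi$, adapted bases minimize $\sum_s e^{-\chi(s)}$ among all bases, and the minimum is $\sum_\lambda e^{-\lambda}\dim \mathrm{gr}^\lambda V$.

**Lemma 2.1.** *Let $s_1,\dots,s_N$ range over the nonzero sections of $N$ fixed line bundles.*

1. *Only finitely many polyhedra $\{u\in\mathbb R^N_{\ge0}: (Y,\Delta+\sum u_j\operatorname{div}s_j)\text{ is lc at }y\}$ occur.*
2. *For fixed $u$, log canonicity of this pair at a point $z$ is an open condition on $(s_1,\dots,s_N,z)$ in the Euclidean topology.*

*Proof.* For (1), stratify the parameter space so that there is a simultaneous log resolution over each stratum. For rational $u$, (2) is the semicontinuity of log canonical thresholds [Laz, §9.5.D]. The polyhedra are rational, so each of their points is a convex combination of their rational points. This gives (2) in general. ∎

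**Lemma 2.2.** *Fix $\kappa>0$ and nonzero sections $s_1,\dots,s_N$ of line bundles, not all vanishing at $y$. Let $P$ be the set of probability vectors $u$ such that $(Y,\Delta+\kappa^{-1}\sum u_j\operatorname{div}s_j)$ is lc at $y$. For $c\in\mathbb R^N$ the following are equivalent:*

1. *$c\cdot u\le0$ for all $u\in P$;*
2. *some $v\in\mathrm{Val}_y$ satisfies $c_j\le v(s_j)-\kappa A_\Delta(v)$ for all $j$.*

*Proof.* Clearly (2) implies (1). Assume (1), and fix a log resolution of $\Delta+\sum\operatorname{div}s_j$. Let $E$ run over the components of its normal crossing divisor whose images contain $y$. The cone over $P$ is defined by $u\ge0$ and the inequalities
$$\textstyle\sum_j u_j(\operatorname{ord}_Es_j-\kappa A_\Delta(E))\le0 .$$
By Farkas' lemma there are $\lambda_E\ge0$ with $c_j\le\alpha_j-\kappa\alpha$, where
$$\textstyle\alpha_j=\sum_E\lambda_E\operatorname{ord}_Es_j,\qquad \alpha=\sum_E\lambda_EA_\Delta(E).$$
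It suffices to find $v$ with $v(s_j)\ge\alpha_j$ and $A_\Delta(v)\le\alpha$. Note that $\sum\alpha_jw_j\le\alpha$ whenever $(Y,\Delta+\sum w_j\operatorname{div}s_j)$ is lc at $y$.

Discard the indices with $\alpha_j=0$. If none remain, take $v$ trivial. Otherwise choose rational numbers $0<\alpha_j'\le\alpha_j$ and an integer $m>0$ with all $m/\alpha'_j$ integral. Let $\mathfrak a\subset\mathcal O_{Y,y}$ be generated by the $s_j^{m/\alpha_j'}$. The summation formula of Mustață and Takagi, in the form given in [JM], reads
$$\mathcal J(\Delta;\mathfrak a^\gamma)=\sum_{\sum\gamma_j=\gamma}\mathcal J\Big(\Delta+\sum_j\frac{m\gamma_j}{\alpha_j'}\operatorname{div}s_j\Big).$$
If the left side is trivial at $y$, so is one summand, and then $m\gamma\le\alpha$. Thus $\operatorname{lct}_y(\Delta;\mathfrak a)\le\alpha/m$. A divisorial valuation computing this threshold, scaled so that $v(\mathfrak a)=m$, has $v(s_j)\ge\alpha'_j$ and $A_\Delta(v)\le\alpha$.

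Retract $v$ to a monomial valuation on the fixed resolution. This preserves the $v(s_j)$, does not increase $A_\Delta$, and stays in $\mathrm{Val}_y$. These monomial valuations with $A_\Delta\le\alpha$ form a finite union of compact simplices. Let $\alpha_j'\to\alpha_j$ and take a limit point. ∎

**Lemma 2.3.** *Fix an ample $\mathbb Q$-divisor $L$ and $T>0$. Every sufficiently large and divisible $a$ has the following property. Let $D\equiv cL$ be an effective $\mathbb R$-divisor with $c\le T$ and $(Y,\Delta+D)$ lc at $y$. Let $v\in\mathrm{Val}_y$ have centre $Z$ and satisfy $v(D)=A_\Delta(v)$. If $Z'\ni y$ is a subvariety not contained in $Z$, then some section of $aL$ vanishes on $Z$ but not on $Z'$.*

*Proof.* Choose $m$ with $I_Z(mL)$ globally generated. For small $\epsilon>0$, the valuation $v$ shows that
$$\mathcal J=\mathcal J(\Delta+(1-\epsilon)D;\,I_Z^{1/m})\subseteq I_Z.$$
Near $y$ this ideal is trivial outside $Z$, because $(Y,\Delta+(1-\epsilon)D)$ is klt at $y$. So it is trivial at the generic point of $Z'$.

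Fix a very ample $H$. By Nadel vanishing and Castelnuovo–Mumford regularity, $\mathcal J(aL)$ is globally generated once $(a-T-1)L-K_Y-\Delta-nH$ is ample. ∎

For a countable set $\Lambda$, the order of an element of $\mathbb C[[\zeta_1,\dots,\zeta_d]]^\Lambda$ is the least order of its components. For a finite-dimensional subspace $U$, let $M(U)$ be the sum of the orders of an adapted basis.

**Lemma 2.4.** *Fix an ample $\mathbb Q$-divisor $L$ and $0<p<p_0$. Every sufficiently large and divisible $a$ has the following property. Let $Z$ be a subvariety of dimension $d>0$ with $L^d\cdot Z\ge p_0^d$, and let $z$ be a smooth point of $Z$. Let $V\subset\widehat{\mathcal O}_{Z,z}$ be the image of $H^0(Y,aL)$ in a local trivialization. If $U_0,U_1,\ldots\subset\widehat{\mathcal O}_{Z,z}^{\,\Lambda}$ are finite-dimensional subspaces with $VU_j\subseteq U_{j+1}$, then*
$$\frac{M(U_j)}d\ \ge\ pa\sum_{l<j}\dim U_l-\frac12\dim U_j .$$

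*Proof.* Order monomials by degree and then lexicographically. Initial terms are lowest terms.

Fix $a_0$ with $H=a_0L$ very ample, and put $e=\lceil(a_0p_0)^d\rceil\le\deg_HZ$. A general projection gives sections $x_0,\dots,x_d,x$ of $H$ such that, on $Z$, the $x_i$ are algebraically independent and $x$ has degree $\deg_HZ$ over the field they generate. So for $m\ge e$ the restriction of $H^0(Y,mH)$ to $Z$ has dimension at least $e(m-e)^d/d!$.

Take $m=a/a_0-d$, and let $\Sigma\subset\mathbb N^d$ be the set of initial exponents of this restriction. For $a$ large, independently of $Z$ and $z$, we have $\#\Sigma\ge(pa)^d/d!$. Zero and the unit vectors are initial exponents of sections of $H$. Hence the initial exponents of $V$ include $\Sigma+\{0,1\}^d$.

Order $\mathbb N^d\times\Lambda$ first by the monomial and then by a well-ordering of $\Lambda$. The initial terms $(\alpha,\lambda)$ of $U_j$ number $\dim U_j$, and the sum of their degrees $|\alpha|$ is $M(U_j)$. Fix $\lambda\in\Lambda$, and let $S_j\subset\mathbb N^d$ be the set of exponents occurring with this label. With $Q=[0,1]^d$ we have
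$$(S_j+Q)+(\Sigma+Q)\subseteq S_{j+1}+Q .$$
Put $\ell_j=(d!\,\#S_j)^{1/d}$. The Brunn–Minkowski inequality gives $\ell_{j+1}\ge\ell_j+pa$ when $S_j\neq\emptyset$. So in all cases
$$\ell_{j+1}^{d+1}-\ell_j^{d+1}\ge(d+1)pa\,\ell_j^d.$$
Among subsets of $\mathbb R^d_{\ge0}$ of given volume, a standard simplex minimizes the integral of $|x|=\sum x_i$. Therefore
$$\sum_{\alpha\in S_j}\Big(|\alpha|+\frac d2\Big)=\int_{S_j+Q}|x|\,dx\ \ge\ \frac d{d+1}\cdot\frac{\ell_j^{d+1}}{d!}\ \ge\ d\,pa\sum_{l<j}\#S_l .$$
Sum over $\lambda$. ∎

## 3. The variational problem

Let $L$ be an ample $\mathbb Q$-divisor. Let $\Delta_1,\dots,\Delta_r$ be as in Theorem E, and write $A_i=A_{\Delta_i}$. Fix $0<b<p<p_0$ and assume that
$$L^d\cdot Z\ge p_0^d\quad\text{for all subvarieties } Z\ni y \text{ of dimension } 0<d\le n .$$
We choose three more parameters, in this order:

* a real number $T\ge1$;
* a multiple $a$ of $r$ such that $(a/r)L$ is very ample, $a/r$ satisfies Lemma 2.3 for every $\Delta_i$, and $a$ satisfies Lemma 2.4;
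* a large real number $k$.

Put
$$R_j=H^0(Y,jaL),\qquad J=\lfloor Tk\rfloor,\qquad \rho=e^{-b/k},$$
and fix $h\in R_1$ with $h(y)\ne0$. For $\mathbf v=(v_1,\dots,v_r)\in\mathrm{Val}_y^r$ define order functions on each $R_j$ by
$$\chi_i(s)=v_i(s)-akA_i(v_i),\qquad \chi=\min_i\chi_i .$$
The functional to be minimized is
$$\Phi_k(\mathbf v)=\sum_{j=0}^J\rho^jW_j,\qquad W_j=\sum_\lambda e^{-\lambda}\dim\mathrm{gr}^\lambda_\chi R_j .$$

A *graded basis* $\mathcal B$ is a union of bases of $R_0,\dots,R_J$. For $s\in R_j$ write $j(s)=j$ and $t(s)=j/k$. For a probability vector $u\in\mathbb R^{\mathcal B}$ put
$$D_u=\frac1{ak}\sum_{s\in\mathcal B}u_s\operatorname{div}s\ \equiv\ (u\cdot t)L .$$
Let $P_i(\mathcal B)$ be the polytope of those $u$ for which $(Y,\Delta_i+D_u)$ is lc at $y$. For $u\in P_i(\mathcal B)$ we have
$$u\cdot\chi\le u\cdot\chi_i=ak\,(v_i(D_u)-A_i(v_i))\le0 .$$
Call $u$ *tight* if $u\cdot\chi=0$. If $u\in P_i(\mathcal B)$ is tight, then
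$$v_i(D_u)=A_i(v_i),\qquad\text{and}\qquad\chi_i(s)=\chi(s)\ \text{ whenever }u_s>0. \tag{1}$$

For a $\chi$-adapted graded basis, define the probability vector
$$g_s=\rho^{j(s)}e^{-\chi(s)}/\Phi_k(\mathbf v).$$
We write $\langle\cdot\rangle$ for averages with respect to $g$.

**Proposition 3.1.** *The functional $\Phi_k$ attains its minimum. For any minimizer and any $\chi$-adapted graded basis $\mathcal B$, the vector $g$ is a convex combination $\sum\theta_iu^i$, over some of the indices $i$, of tight vectors $u^i\in P_i(\mathcal B)$.*

*Proof.* For any graded basis let
$$\mathcal C(\mathcal B)=\{c\in\mathbb R^{\mathcal B}: c\cdot u\le0\text{ for all }u\in\textstyle\bigcup_iP_i(\mathcal B)\},\qquad \Psi(c)=\sum_s\rho^{j(s)}e^{-c_s}.$$
The element of $\mathcal B$ of degree $0$ has zero divisor. Since the pairs are klt at $y$, each $P_i(\mathcal B)$ therefore contains a vector with all entries positive. It follows that the sublevel sets of $\Psi$ on $\mathcal C(\mathcal B)$ are compact. By Lemma 2.1(1) only finitely many cones occur. So $\Psi$ attains a minimum over all pairs $(\mathcal B,c)$ with $c\in\mathcal C(\mathcal B)$.

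Given such a pair, Lemma 2.2 provides $\mathbf v$ with $\chi(s)\ge c_s$ on $\mathcal B$, and so $\Phi_k(\mathbf v)\le\Psi(c)$. Conversely, given $\mathbf v$ and an adapted $\mathcal B$, the vector $\chi$ lies in $\mathcal C(\mathcal B)$ and $\Psi(\chi)=\Phi_k(\mathbf v)$. Thus $\Phi_k$ attains the same minimum.

For a minimizer and an adapted $\mathcal B$, the vector $\chi$ minimizes $\Psi$ on the convex cone $\mathcal C(\mathcal B)$. Differentiating gives $g\cdot c\le0$ for all $c\in\mathcal C(\mathcal B)$, and $g\cdot\chi=0$. By duality of polyhedral cones, $g$ lies in the convex hull of the $P_i(\mathcal B)$. Since $u\cdot\chi\le0$ on each of them, every vector that occurs with positive coefficient is tight. ∎

Fix a minimizer and write $\Phi=\Phi_k(\mathbf v)$.

* Call an index $i$ *active* if $P_i(\mathcal B)$ contains a tight vector for some adapted $\mathcal B$.
* Call a nonzero $s\in R_j$ *punctual* if $\chi_i(s)>\chi(s)$ for every active $i$ such that $v_i$ has positive-dimensional centre.

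The classes of punctual sections, together with $0$, form a subspace $N_j^{\lambda,\mathrm{pt}}\subseteq\mathrm{gr}^\lambda_\chi R_j$. Put
$$W_j^+=\sum_\lambda e^{-\lambda}\dim\big(\mathrm{gr}^\lambda_\chi R_j/N_j^{\lambda,\mathrm{pt}}\big)\le W_j.$$

The next proposition is the main step. It says that almost all of the weight is punctual.

**Proposition 3.2.** *Let $\varepsilon>0$. Suppose that $T$ is large in terms of $n,b,p,\varepsilon$, and that $k$ is large. Then every minimizer with $b\langle t\rangle\le n+2$ satisfies*
$$\langle\rho^{J-j}\rangle\le\varepsilon,\qquad \sum_{j\le J}\rho^jW_j^+\le\varepsilon\Phi .$$

*Proof.* For $k\ge6$, Markov's inequality applied to the event $t>T/2$ gives
$$\langle\rho^{J-j}\rangle\le\frac{2(n+2)}{bT}+e^{-bT/3}. \tag{2}$$
This proves the first assertion.

Let $Z_1,\dots,Z_m$ be the distinct positive-dimensional centres of the active $v_i$, with dimensions $d_1\ge\dots\ge d_m$. If there are none, then $W_j^+=0$ and we are done.

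By (1), Lemma 2.3 applies to each of these centres. Taking a product of $r$ sections of $(a/r)L$, we find $\sigma_c\in R_1$ that vanishes at $y$ and on all $Z_{c'}$ with $c'>c$, but not on $Z_c$.

*Step 1: refining the valuations.* Choose a general point $z_c\in Z_c$ for each $c$.

Let $i$ be active with centre $Z_c$. On some log resolution of $\Delta_i$, the valuation $v_i$ is monomial with positive weights at the generic point of a stratum $S$ dominating $Z_c$. By generic smoothness there is a point $w\in S$ over $z_c$ at which $S\to Z_c$ is smooth. We may take $w$ outside all boundary components not containing $S$.

Take coordinates $(x,\zeta,\eta)$ at $w$ as follows. The $x$ define the boundary components containing $S$. The functions $\zeta_1,\dots,\zeta_{d_c}$ are pulled back from $Y$ and restrict to coordinates on $Z_c$ at $z_c$. Trivialize $aL$ by $h$.

Taking the part of $v_i$-weight $\lambda+akA_i(v_i)$ in the power series of a section defines linear maps
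$$\iota_i:\mathrm{gr}_\chi^\lambda R_j\longrightarrow\mathbb C[[\zeta]]^\Lambda=\widehat{\mathcal O}_{Z_c,z_c}^{\,\Lambda},$$
where $\Lambda$ is the set of monomials in $x,\eta$. The kernel consists of the classes with $\chi_i>\lambda$. Moreover $\iota_i(\sigma s)=\sigma|_{Z_c}\cdot\iota_i(s)$ for $\sigma\in R_1$.

Let $o_i(s)$ be the $\zeta$-order of the part of $s$ of lowest $v_i$-weight. Define an order function with values in lexicographically ordered $\mathbb R^2$ by
$$\hat\chi_i(s)=\big(\chi_i(s),\ o_i(s)/d_c-ak\big),$$
and put $z(i)=z_c$. If $i$ is active with centre $y$, put $\hat\chi_i=(\chi_i,0)$ and $z(i)=y$.

For every active $i$, every graded basis and every probability vector $u$, we claim that
$$(Y,\Delta_i+D_u)\text{ is lc at }z(i)\quad\Longrightarrow\quad\sum_su_s\hat\chi_i(s)\le(0,0). \tag{3}$$
This is clear if the centre is $y$. Otherwise, modify $v_i$ by giving each $\zeta_l$ a small weight $\epsilon>0$. The new monomial valuation has centre $z_c$ on $Y$ and log discrepancy $A_i(v_i)+d_c\epsilon$. Its value on each basis element $s$ is $v_i(s)+\epsilon\, o_i(s)$. Testing log canonicity on it for all small $\epsilon$ gives (3).

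*Step 2: a basis with large refined orders.* We construct a $\chi$-adapted graded basis and real numbers $\beta_s$ such that
$$\hat\chi_i(s)\ge(\chi(s),\beta_s)\quad\text{for all active } i, \tag{4}$$
and
$$\Phi\,(g\cdot\beta)\ \ge\ G:=\sum_{j\le J}\rho^j\Big(pa\sum_{l\le j-2}W_l^+-\big(ak+\tfrac12\big)W_j^+\Big). \tag{5}$$

Fix $\lambda$ and write $N_j=\mathrm{gr}^\lambda_\chi R_j$. Let $\pi_c$ be the direct sum of the maps $\iota_i$ over the active $i$ with centre $Z_c$. Put
$$N_j^c=\bigcap_{c'<c}\ker\pi_{c'}\subseteq N_j,\qquad U^c_j=\pi_c(N_j^c).$$
Then $R_1|_{Z_c}\cdot U_j^c\subseteq U^c_{j+1}$. Also $N_j^{\lambda,\mathrm{pt}}=\bigcap_c\ker\pi_c$. So
$$n_j:=\dim N_j/N_j^{\lambda,\mathrm{pt}}=\sum_c\dim U_j^c,$$
and $n_j$ is nondecreasing in $j$.

Form a basis of $N_j$ from three kinds of elements.

1. Take a basis of $N_j^{\lambda,\mathrm{pt}}$, and assign $\beta=0$.
2. If $j\ge1$, then for each $c$ lift an adapted basis of $U^c_{j-1}$ to elements $\xi\in N^c_{j-1}$. Take the products $\sigma_c\xi$, and assign $\beta=\operatorname{ord}(\pi_c\xi)/d_c-ak$.
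3. Complete to a basis in any way, and assign $\beta=-ak$.

The elements of the first two kinds are independent. Indeed, $\pi_{c'}(\sigma_c\xi)=0$ for $c'\ne c$, and multiplication by $\sigma_c|_{Z_c}$ is injective.

Lift these bases to $R_j$. Inequality (4) is immediate for the first and third kinds. For the second kind, $\chi_i>\lambda$ for every active $i$ whose centre is not $Z_c$; when that centre is $y$, this uses $\sigma_c(y)=0$. If the centre is $Z_c$ and $\chi_i=\lambda$, then $o_i\ge\operatorname{ord}(\pi_c\xi)$. So (4) holds in all cases.

By Lemma 2.4, the sum of the numbers $\beta$ over this basis of $N_j$ is
$$\sum_c\frac{M(U^c_{j-1})}{d_c}-ak\,n_j\ \ge\ pa\sum_{l\le j-2}n_l-\big(ak+\tfrac12\big)n_j ,$$
where $U^c_{-1}=0$. Multiplying by $\rho^je^{-\lambda}$ and summing gives (5).

*Step 3: specialization.* We show that $G\le0$. Note that $G$ does not depend on the points $z_c$.

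Choose sequences of general points $z_c^\nu\to y$ in the Euclidean topology. Step 2 gives bases $\mathcal B^\nu$ and vectors $\beta^\nu$. Index all these bases by one set, so that the vectors $j$, $\chi$ and $g$ do not depend on $\nu$.

Fix a Hermitian inner product on each $R_j$. Apply the Gram–Schmidt process to $\mathcal B^\nu$ in order of decreasing $(\chi(s),\beta_s^\nu)$. This preserves adaptedness, the values of $\chi$, and (4). After passing to a subsequence, $\mathcal B^\nu$ converges to an orthonormal graded basis $\mathcal B$. This basis is $\chi$-adapted, because the subspaces $F^\lambda R_j$ are closed and independent of $\nu$.

Apply Proposition 3.1 to $\mathcal B$ and write $g=\sum\theta_iu^i$. Each index that occurs is active. By Lemma 2.1(2), for large $\nu$ the pair $(Y,\Delta_i+D_{u^i})$ formed with $\mathcal B^\nu$ is lc at $z^\nu(i)$. Then (3) and (4) give
$$(u^i\cdot\chi,\ u^i\cdot\beta^\nu)\le(0,0).$$
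The first entry is $0$, so $u^i\cdot\beta^\nu\le0$. Hence $g\cdot\beta^\nu\le0$, and $G\le0$ by (5).

*Step 4: summation.* Since $1-\rho\le b/k$, for any $w_l\ge0$ and $e\in\{1,2\}$ we have
$$\sum_{j\le J}\rho^j\sum_{l\le j-e}w_l\ \ge\ \frac kb\sum_{l\le J}\rho^lw_l\,(\rho^e-\rho^{J-l}). \tag{6}$$
Combining this with $G\le0$ and $W_l^+\le W_l$ gives
$$\Big(\rho^2-\frac bp\Big(1+\frac1{2ak}\Big)\Big)\sum_{j\le J}\rho^jW_j^+\ \le\ \Phi\,\langle\rho^{J-j}\rangle .$$
As $k\to\infty$ the first factor tends to $1-b/p>0$. The second assertion now follows from (2). ∎

## 4. Proof of Theorem E

Assume first that $L$ is ample. Choose $\ell>n$ with $L^n\ge\ell^n$. Choose $C_0>0$ such that
$$v(G)\le C_0A_i(v)\quad\text{for all } i,\text{ all } v\in\mathrm{Val}_y,\text{ and all effective }G\equiv L. \tag{7}$$
Such a constant exists for the following reasons. We have $v(G)\le\operatorname{mult}_y(G)A_Y(v)$, where $A_Y$ is the log discrepancy without boundary. The multiplicity is at most $L\cdot H^{n-1}$ for a very ample $H$. Finally, $A_Y\le(1+\gamma^{-1})A_i$ on $\mathrm{Val}_y$ if $(Y,(1+\gamma)\Delta_i)$ is lc at $y$.

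Put $\tau=1-n/\ell$. Define $\eta>0$, $\delta$ and $b$ by
$$e^{-2\eta}=\big(e^{\tau}n/\ell\big)^n,\qquad \delta=\min\{1,\eta/(3C_0)\},\qquad b=n-\delta/8 .$$
Take $p_0=n$ and $p\in(b,n)$. Choose $\varepsilon\in(0,1)$ with
$$\frac{n-\delta/2+2\varepsilon}{1-\varepsilon}\le n-\frac\delta4 .$$
We use §3 with $T$ large, then $a$, then $k$ large.

**Step 1: every minimizer has $akA_i(v_i)\ge\delta$ for all $i$.**

Let $\mathbf 0$ be the tuple of trivial valuations. Let $\mathbf w$ be the tuple with all entries equal to $\frac\tau{ak}\operatorname{ord}_y$. We have $A_i(\operatorname{ord}_y)\le n$ and $\dim R_j\sim(ja)^nL^n/n!$. At most $\binom{m+n-1}n$ elements of an $\operatorname{ord}_y$-adapted basis have order less than $m$. Passing to Riemann sums gives
$$\limsup_{k\to\infty}\frac{\Phi_k(\mathbf w)}{\Phi_k(\mathbf 0)}\le e^{\tau n}\,\frac{\int_0^T\int_0^1t^ne^{-bt-\tau\ell tx}\,nx^{n-1}\,dx\,dt}{\int_0^Tt^ne^{-bt}\,dt}.$$
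The right side is independent of $a$. As $T\to\infty$ it tends to $e^{\tau n}(1+\tau\ell/b)^{-n}\le e^{-2\eta}$. So for large $T$ and $k$,
$$\min\Phi_k\le e^{-\eta}\Phi_k(\mathbf 0).$$

For a minimizer, (7) gives $\chi(s)\le v_i(s)\le C_0\,t(s)\,akA_i(v_i)$. The mean of $t$ for the weights $\rho^j\dim R_j$ has limit at most $(n+1)/b<3$. By Jensen's inequality, for large $k$,
$$\min\Phi_k\ge e^{-3C_0akA_i(v_i)}\,\Phi_k(\mathbf 0).$$
The two inequalities prove the claim.

**Step 2: there are arbitrarily large $k$ at which minimizers satisfy**
$$b\langle t\rangle\le n+1-\delta/2. \tag{8}$$

The function $\mu(k)=\log\min\Phi_k-(n+1)\log k$ is bounded above for $k\ge1$, by comparison with $\mathbf 0$. Fix a small $\gamma>0$. Along a geometric progression of ratio $1+\gamma$, there are therefore arbitrarily large $k$ such that
$$\mu(k)\le\mu(k')+\gamma^2,\qquad\text{where } k'=k/(1+\gamma).$$

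Use a minimizer $\mathbf v$ at level $k$ as a competitor at level $k'$. By Step 1, replacing $k$ by $k'$ raises $\chi$ by at least $\gamma\delta/(1+\gamma)$. It also replaces $\rho^j$ by $\rho^je^{-\gamma bt}$ and does not increase $J$. Hence
$$\min\Phi_{k'}\le e^{-\gamma\delta/(1+\gamma)}\,\langle e^{-\gamma bt}\rangle\,\min\Phi_k .$$
Take logarithms and use $0\le t\le T$. This gives
$$\frac{\gamma\delta}{1+\gamma}-(n+1)\gamma-\gamma^2\ \le\ \log\langle e^{-\gamma bt}\rangle\ \le\ -\gamma b\langle t\rangle+\frac{\gamma^2b^2T^2}2 .$$
For $\gamma$ small in terms of $\delta$, $b$ and $T$, this is (8).

Fix such a $k$, so large that $\rho\ge1-\varepsilon$ and Proposition 3.2 applies. Fix a minimizer.

**Step 3: removing the divisor of $h$.**

Refine the $\chi$-filtration of each $R_j$ by inserting the preimages of the subspaces $N_j^{\lambda,\mathrm{pt}}$. Choose $\mathcal B$ adapted both to this refinement and to the filtration by the subspaces $h^eR_{j-e}$. By Proposition 3.2, the non-punctual elements of $\mathcal B$ have total $g$-weight at most $\varepsilon$.

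For $s\in\mathcal B$, let $\nu(s)$ be the largest $e$ with $s\in h^eR_{j(s)-e}$. Every centre contains $y$, so multiplication by $h$ preserves $\chi$. Therefore
$$\sum_{s\in\mathcal B\cap R_j}\nu(s)e^{-\chi(s)}=\sum_{l<j}W_l .$$
By (6) and Proposition 3.2, $b\langle\nu/k\rangle\ge\rho-\varepsilon\ge1-2\varepsilon$. So by (8) the nonnegative function $t^\circ=t-\nu/k$ satisfies
$$b\langle t^\circ\rangle\le n-\delta/2+2\varepsilon .$$

Write $g=\sum\theta_iu^i$ as in Proposition 3.1. The $u^i$ supported on non-punctual elements have total coefficient at most $\varepsilon$. Hence some $u=u^{i_0}$ has a punctual element $s_0$ in its support and satisfies
$$u\cdot t^\circ\le c_*:=\frac{n-\delta/4}{n-\delta/8}<1 .$$
Put
$$D_0=D_u-\frac{u\cdot\nu}{ak}\operatorname{div}h.$$
This $\mathbb R$-divisor is effective, agrees with $D_u$ near $y$, and satisfies $D_0\equiv cL$ with $c\le c_*$.

The pair $(Y,\Delta_{i_0}+D_0)$ is lc at $y$. Now let $i$ be any index such that $(Y,\Delta_i+D_0)$ is lc at $y$. Then the tight vector $u$ lies in $P_i(\mathcal B)$, so $i$ is active. By (1), $v_i(D_0)=A_i(v_i)$ and $\chi_i(s_0)=\chi(s_0)$. Since $s_0$ is punctual, the centre of $v_i$ is $y$. We have proved:

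$(*)$ *At least one pair $(Y,\Delta_i+D_0)$ is lc at $y$. Each pair that is lc at $y$ has a valuation of log discrepancy zero centred exactly at $y$.*

The constant $c_*$ depends only on $n$, $\ell$ and $C_0$.

**Step 4: nef $L$, and perturbation.**

Let $L$ satisfy $(\mathrm F_y)$. By Nakamaye's theorem [Laz, Theorem 10.3.5], $y$ is not in the augmented base locus of $L$. So $L\equiv H'+E$, with $H'$ an ample $\mathbb Q$-divisor and $E\ge0$ missing $y$.

The ample divisors $L+\epsilon H'$, for rational $0<\epsilon\le1$, satisfy $(\mathrm F_y)$ with common constants $\ell$ and $C_0$. Take $2\epsilon<1-c_*$, and let $D_0\equiv c(L+\epsilon H')$ be the divisor constructed above. Then $D_1=D_0+2\epsilon E$ satisfies $(*)$, and
$$L-D_1\equiv(1-c-2\epsilon)L+(2-c)\epsilon H'$$
is ample.

Let $G$ be a general very ample divisor through $y$. Put $D=(1-\epsilon_1)D_1+\epsilon_2G$ with $0<\epsilon_1\ll\epsilon_2\ll1$. Then $L-D$ is ample. By $(*)$, no pair $(Y,\Delta_i+D)$ is lc at $y$. By Bertini's theorem, $(Y,\Delta_{i_0}+D)$ is klt on a punctured neighbourhood of $y$. These properties persist under small changes of the coefficients of $D$, so we may take them rational. ∎

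## 5. Proof of Theorem A

### Hodge-theoretic input

Let $\mathbb V$ be a polarized variation of Hodge structure of geometric origin on a dense open set $U\subseteq Y$. Fix $e$ with $F^{e+1}=0$, and give $\mathcal E=F^e$ the Hodge metric. Let $S(\mathbb V)$ be the sheaf on $Y$ of holomorphic sections of $\omega_U\otimes\mathcal E$ that are locally square integrable on $Y$. This construction is additive in $\mathbb V$ and is unchanged by shrinking $U$. We use three standard facts.

**(H1)** The bundle $\mathcal E$ is Nakano semipositive, by Griffiths' curvature formula [Sch, §7].

**(H2)** Suppose that $Y\setminus U$ is a simple normal crossing divisor $\sum C_l$ near $y$, with $C_l=\{z_l=0\}$. On a local cover $z_l=w_l^m$ with unipotent monodromy, $\mathcal E$ extends to a subbundle $\bar{\mathcal E}$ of the canonical extension. In a frame of $\bar{\mathcal E}$, the metric and its inverse grow at most like a power of $\sum|\log|w_l||$ [Sch], [CKS].

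**(H3)** Let $f:V\to Y$ be a surjective morphism of smooth projective varieties, of relative dimension $e$. Then $R^qf_*\omega_V=S(R^{e+q}f_*\mathbb Q|_U)$. For a normal crossing discriminant this is Kollár's description by the upper canonical extension [Ko86, II, Theorem 2.6], which is the sheaf with the frame $e_i$ below. The general case follows because both sides are compatible with birational pushforward [Ko86].

In (H2) the metric is in fact bounded below. Indeed, for a local section $\xi$ of $\bar{\mathcal E}^\vee$, the function $\log|\xi|$ is plurisubharmonic off the divisor by (H1), and has at most $\log\log$ growth. Apply the maximum principle to $\log|\xi|+\epsilon\sum\log|w_l|$ and let $\epsilon\to0$. This shows that $|\xi|$ is locally bounded.

Choose a frame $\bar e_i$ of $\bar{\mathcal E}$ consisting of eigenvectors for the Galois group of the cover. For each $i$ there is a unique monomial $\prod w_l^{c_{il}}$, with $0\le c_{il}<m$, such that $\prod w_l^{c_{il}}\,dw\otimes\bar e_i$ is invariant. Here $dw$ is the coordinate $n$-form on the cover. These sections descend to a frame $e_i$ of $\omega_U\otimes\mathcal E$ near $y$. Put
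$$\alpha_{il}=1-\frac{c_{il}+1}m\in[0,1),\qquad\Delta_i=\sum_l\alpha_{il}C_l,\qquad\phi_i=\prod_l|z_l|^{-2\alpha_{il}}.$$
With respect to a smooth volume form, and for suitable $c,N>0$, we then have
$$c\sum_i|f_i|^2\phi_i\ \le\ \Big|\sum_if_ie_i\Big|^2\ \le\ c^{-1}\Big(1+\sum_l\big|\log|z_l|\big|\Big)^N\sum_i|f_i|^2\phi_i . \tag{9}$$
In particular $S(\mathbb V)$ is free near $y$ with basis $e_i$. Each $(Y,\Delta_i)$ is klt at $y$.

### The case of smooth $X$ and $B=0$

By (H3), $\mathcal F=R^qf_*\omega_X$ has the form $S(\mathbb V)$. Trivialize $L$ near $y$. Let $\varphi$ be a nonzero linear functional on the fibre of $\mathcal F\otimes L$ at $y$. It suffices to find a global section on which $\varphi$ is nonzero.

Apply Theorem E to the boundaries $\Delta_i$ with $\varphi(e_i)\ne0$. We obtain $D$ and an index $i_0$ with $\varphi(e_{i_0})\ne0$ such that $(Y,\Delta_{i_0}+D)$ is klt on a punctured neighbourhood of $y$.

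Since $L-D$ is ample, $L$ has a singular metric $h_D$ with curvature $[D]+\omega$, where $\omega$ is a Kähler form. Let $\xi$ be a cutoff function with small support, equal to $1$ near $y$. By (9) and the klt property, $\bar\partial(\xi e_{i_0})$ is square integrable for $h_D$. The logarithmic factor is harmless because klt is an open condition.

Shrink $U$ so that it is affine and disjoint from $D$. By (H1) and the $L^2$ existence theorem [Dem, Théorème 4.1], there is a section $u$ on $U$, square integrable for $h_D$, with $\bar\partial u=\bar\partial(\xi e_{i_0})$.

Then $\sigma=\xi e_{i_0}-u$ is holomorphic on $U$. It is square integrable for a smooth metric on $L$, so $\sigma\in H^0(Y,\mathcal F\otimes L)$.

Near $y$ we have $u=\sum u_ie_i$ with $u_i$ holomorphic, and (9) gives $u_i\in\mathcal J(\Delta_i+D)$. Hence $u_i(y)=0$ whenever $\varphi(e_i)\ne0$. Therefore $\varphi(\sigma)=\varphi(e_{i_0})\ne0$.

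### The reducible case

We follow the weight argument of [Ka09, §5]. The sheaf $\omega_X(B)$ has a finite filtration whose graded pieces are the sums $\bigoplus\omega_V$ over the strata $V$ of each codimension. This gives a spectral sequence converging to $R^\bullet f_*\omega_X(B)$, whose $E_1$ terms are sums of sheaves $R^qf_*\omega_V$.

Over a dense open subset of $Y$, it is the top Hodge piece of the weight spectral sequence of a variation of mixed Hodge structure. There $d_1$ is induced by Gysin morphisms, and the sequence degenerates at $E_2$ ([Ka09, §4], [FF]).

By (H3) the $E_1$ terms are torsion-free. So the $E_1$ complex on all of $Y$ is obtained by applying $S$ to complexes of polarizable pure variations. Such complexes split, by semisimplicity. Thus each $E_2$ term is a direct summand of an $E_1$ term, and is torsion-free. The higher differentials vanish generically, hence everywhere.

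It follows that $R^qf_*\omega_X(B)$ is an iterated extension of direct summands $\mathcal G$ of sums of sheaves $R^qf_*\omega_V$. Each $\mathcal G\otimes L$ is generated at $y$, by the previous case. Since $L$ is nef and big and $V$ dominates $Y$, Kollár's vanishing theorem gives $H^1(Y,\mathcal G\otimes L)=0$ ([Ko86], [EV]). These two properties together pass to extensions. ∎

## 6. Proof of Theorem B

Apply Theorem E with $r=1$ and $\Delta_1=0$. We get $D$ such that $L-D$ is ample and $y$ is an isolated zero of $\mathcal J(D)$.

**Part (1).** We may assume that $\mathcal F=f_*\omega_{X/Y}^m\neq0$. By invariance of plurigenera [Siu], $\mathcal F$ is locally free near $y$, with fibre $H^0(X_y,\omega_{X_y}^m)$.

On the smooth fibres, consider the relative Bergman kernel
$$\mathsf B=\sup\Big\{|s|^2:\int|s|^{2/m}\le1\Big\}.$$
By [BP] and [PT, Theorem 4.2.2], $\mathsf B^{-(m-1)/m}$ extends to a semipositively curved singular metric on $\omega_{X/Y}^{m-1}$. If the fibres are disconnected, we apply this over a resolution of the Stein factorization, after modifying $X$ away from $X_y$. We then multiply by the metric defined by the ramification divisor, which misses $X_y$.

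For a section $s$ of $\mathcal F$ near $y$ we have $\mathsf B\ge c|s|^2$ with $c>0$. So $|s|^2\mathsf B^{-(m-1)/m}$ is bounded near $X_y$.

Choose a smooth metric $h_L$ on $L$, and write $h_D=h_Le^{-\psi}$ with $h_D$ as in §5. Let $\mathsf h$ be the product metric $\mathsf B^{-(m-1)/m}f^*h_L$ on $N=\omega_{X/Y}^{m-1}\otimes f^*L$. Since $\omega$ is Kähler, the metric $\mathsf he^{-(1+\epsilon)f^*\psi}$ is semipositively curved for all small $\epsilon\ge0$. Also $f^*\psi$ has divisorial singularities. Under these hypotheses, [CDM, Theorem 1.1] says that
$$H^0\big(X,\omega_X\otimes N\otimes\mathcal J(\mathsf h)\big)\longrightarrow H^0\big(X,\omega_X\otimes N\otimes\mathcal J(\mathsf h)/\mathcal J(\mathsf he^{-f^*\psi})\big)$$
is surjective.

Let $s$ be a section of $\mathcal F\otimes\omega_Y\otimes L$ near $y$. By the bound above, it has coefficients in $\mathcal J(\mathsf h)$. Over a punctured neighbourhood of $y$ it has coefficients in $\mathcal J(\mathsf he^{-f^*\psi})$, because there $f$ is smooth and $D$ is klt. So its class extends by zero to a global section of the quotient.

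Lift this class to a global section $\sigma$. Near $X_y$, the difference $\sigma-s$ has coefficients in
$$\mathcal J(\mathsf he^{-f^*\psi})\subseteq\mathcal J(f^*D)=\mathcal J(D)\mathcal O_X\subseteq\mathfrak m_y\mathcal O_X .$$
Thus $\sigma$ and $s$ agree on $X_y$, which proves generation at $y$.

For the Popa–Schnell bound, take $L=H^{l-(m-1)(n+1)}$ and tensor with $(\omega_Y\otimes H^{n+1})^{m-1}$. The latter is globally generated by Theorem A.

**Part (2).** Put $M=K_{X/Y}+\Delta$ and $\mathcal F=f_*\mathcal O_X(mM)$. We use three known facts.

* The $f$-ample divisor $M$ is nef ([Fn18], [PX, Theorem 2.13]).
* After base change to a smooth variety, the total space of the family is slc, and it remains slc on adding the pullback of a simple normal crossing divisor [Ko23, Theorem 4.54].
* On a projective slc pair, a Cartier divisor that exceeds the log canonical divisor by an ample $\mathbb Q$-divisor has no higher cohomology [Fn14].

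Applied to the fibres, the last fact shows that $\mathcal F$ is locally free and commutes with base change, and that the higher direct images vanish.

Let $\mu:Y'\to Y$ be a log resolution of $D$. Choose a small effective exceptional $\mathbb Q$-divisor $G$ such that $\Gamma=\mu^*D+G$ has $\lfloor\Gamma\rfloor=\lfloor\mu^*D\rfloor$ and $\mu^*L-\Gamma$ is ample. Put $N=K_{Y'}+\mu^*L-\lfloor\Gamma\rfloor$. On the pulled-back family $f':(X',\Delta')\to Y'$, the divisor
$$mM'+f'^*N-(K_{X'}+\Delta'+f'^*\{\Gamma\})=(m-1)M'+f'^*(\mu^*L-\Gamma)$$
is ample. Hence $H^1(Y',\mu^*\mathcal F\otimes\mathcal O(N))=0$. Pushing forward gives
$$H^1(Y,\mathcal F\otimes\omega_Y\otimes L\otimes\mathcal J(D))=0 .$$
Since $y$ is an isolated zero of $\mathcal J(D)$, generation at $y$ follows. ∎

## 7. Proof of Theorem D

By Theorem A, $K_Y+L$ is free. Let $y\ne y'$. It suffices to find a section vanishing at exactly one of these points.

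By integrality there is $p_0>n+1$ with $L^d\cdot Z\ge p_0^d$ for all $Z$. Choose $n+1<b<p<p_0$. We use §3 at both points, with $r=1$, $\Delta_1=0$, $\varepsilon=1/2$, and the same $T,a,k$.

We first show that every valuation satisfies
$$\langle t\rangle\le\frac{n+1}b+\frac ck, \tag{10}$$
where $c$ depends only on $aL$.

The ring $R=\bigoplus R_j$ is finite over a polynomial ring $P$ in $n+1$ variables of degree one. Say it is generated over $P$ in degrees at most $c$. Each $F^\lambda R$ is a homogeneous ideal, and
$$W_j=\int_{\mathbb R}e^{-\lambda}\dim(R_j/F^\lambda R_j)\,d\lambda .$$
So it suffices to bound the mean degree of each module $R/(F^\lambda R+R_{>J})$ for the weights $\rho^j$.

By passing to an initial module, this module has the Hilbert function of a direct sum of monomial quotients of $P$, with generators in degrees at most $c$. In a monomial quotient, each exponent has a truncated geometric distribution once the other exponents are fixed. Its mean is therefore at most $\rho/(1-\rho)\le k/b$. This proves (10).

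For large $k$ we thus have $\langle t\rangle<1$, and Proposition 3.2 applies. The single index is active by Proposition 3.1. If its centre had positive dimension, no section would be punctual, contradicting Proposition 3.2. So the minimizers $v$ and $v'$ at the two points have centres exactly $y$ and $y'$.

By symmetry, assume $\Phi_k(v)\ge\Phi_k(v')$. Choose a graded basis adapted to both order functions $\chi$ and $\chi'$. Let $g$ be the weight vector of $v$, and put $D_0=D_g\equiv\langle t\rangle L$.

By Proposition 3.1, $(Y,D_0)$ is lc at $y$, with $v(D_0)=A_Y(v)$ and $g\cdot\chi=0$. By Jensen's inequality,
$$1\ge\frac{\Phi_k(v')}{\Phi_k(v)}=\langle e^{\chi-\chi'}\rangle\ge e^{-g\cdot\chi'} .$$
Hence $g\cdot\chi'\ge0$, which means that $v'(D_0)\ge A_Y(v')$.

Perturb $D_0$ as in Step 4 of §4, using a general sufficiently ample divisor through both points. We obtain $D$ such that $L-D$ is ample, $\mathcal J(D)$ vanishes at $y'$, and $y$ is an isolated zero of $\mathcal J(D)$. Nadel vanishing gives a section of $K_Y+L$ that is nonzero at $y$ and zero at $y'$. ∎

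## 8. Proof of Theorem C

It suffices to treat $n=2$. For larger $n$, take the product of $f$ with the identity of $\mathbb P^{n-2}$, and use $H\boxtimes\mathcal O(1)$. Fix an integer $e>\max\{l,2\}$.

**The surface.** We use Miranda's construction [Laz, Example 5.2.1]. Take an irreducible plane curve of degree $e+1$ with an ordinary $e$-fold point $y$. This curve is rational.

Non-integral curves of degree $e+1$ have codimension at least two. So a general pencil containing this curve has only integral members. Blow up its base points to get a fibration $Y\to\mathbb P^1$. Let $C\ni y$ be the fibre given by our curve, and let $S$ be one of the exceptional sections.

The divisor $H=2C+S$ satisfies $H^2=3$ and $H\cdot S=H\cdot C=1$. All fibres are integral, so $H$ is ample by Nakai's criterion.

**The sheaf.** Let $C'$ be a general fibre. For some $a\ge2$, choose a smooth $G\in|aH|$ through $y$, transverse to all branches of $C$. Let $N>ea$ be a multiple of $a$, and put
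$$\Delta=\Big(1-\frac1N\Big)C+\frac1NC'+\frac1aG,\qquad\text{so that}\quad N\Delta\in|N(C+H)| .$$
The coefficients of $\Delta$ are less than $1$, and $e<\operatorname{mult}_y\Delta<e+1$. One blow-up resolves $\Delta$ near $y$, so $\mathcal J(\Delta)_y=\mathfrak m_y^{e-1}$. Put
$$\mathcal G=\omega_Y(C+H)\otimes\mathcal J(\Delta).$$

We claim that $\mathcal G\otimes H^l$ is not generated at $y$. Its fibre at $y$ is $\mathfrak m_y^{e-1}/\mathfrak m_y^e$, which has dimension $e$.

Pull a global section back to the normalization $\mathbb P^1$ of $C$. We get a section of a line bundle of degree
$$(K_Y+C+(l+1)H)\cdot C=e(e-1)+l-1 .$$
It vanishes to order at least $e-1$ at each of the $e$ points over $y$. Such sections form a space of dimension $l$.

The pullback determines the class of the original section in $\mathfrak m_y^{e-1}/\mathfrak m_y^e$, because a nonzero binary form of degree $e-1$ cannot vanish in $e$ distinct directions. So global sections span a subspace of the fibre of dimension at most $l<e$. This proves the claim.

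**The fibration.** Let $f_0:X_0\to Y$ be an equivariant resolution of the cyclic cover of degree $N$ defined by $N\Delta\in|N(C+H)|$. It is irreducible, since $C'$ has multiplicity one in $N\Delta$. By the standard description of cyclic covers [EV, §3], applied on a log resolution of $\Delta$, the sheaf $\mathcal G$ is one of the $\mu_N$-eigensheaves of $f_{0*}\omega_{X_0}$.

Let $\Gamma$ be a connected étale $\mu_N$-cover of a curve of genus two. Every character of $\mu_N$ occurs in $H^0(\Gamma,\omega_\Gamma)$. The diagonal action on $X_0\times\Gamma$ is free, so $X=(X_0\times\Gamma)/\mu_N$ is smooth and projective.

The induced morphism $f:X\to Y$ has general fibre $\Gamma$, hence connected fibres. Moreover
$$f_*\omega_X=\big(f_{0*}\omega_{X_0}\otimes H^0(\Gamma,\omega_\Gamma)\big)^{\mu_N}$$
has $\mathcal G$ as a direct summand. Therefore $f_*\omega_X\otimes H^l$ is not globally generated. ∎

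In particular, the hypothesis on the discriminant in Theorem A cannot be dropped.
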